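\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}
\title{Geodesics and waves at an arbitrary isolated singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an isolated singular point of a subanalytic set of any dimension, for instance of a real or complex projective variety, with the metric induced by a smooth ambient metric. No normal form is assumed. We show that the geodesics starting at this point form a compact space, which has the \v Cech cohomology of the link and carries a continuous, surjective exponential map. Our main theorem says that singularities of waves follow these geodesics: they pass through the singular point without delay and without loss of derivatives. This extends the diffractive theorem of Melrose and Wunsch, and with it the Poisson relation, from cones to all isolated singularities. The proof rests on a Morawetz estimate, obtained from a logarithmic dilation field and the nonlinear multiplier $u\log u^2$.
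\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a smooth Riemannian manifold the geodesics through a point are organized by the exponential map, and by H\"ormander's theorem they carry the singularities of solutions of the wave equation. One would like to have both statements at a singular point of an algebraic variety.

For conical singularities both were proved by Melrose and Wunsch \cite{MW}. Grandjean and Grieser \cite{GG} set the general aim of understanding the family of geodesics starting at a singularity, with wave propagation as one motivation. They treated cusps, and found that already there the exponential map need not be injective. Both papers use a resolution on which the rescaled geodesic vector field can be linearized. A general singularity has no such known model: it consists of thick and thin parts which shrink at many different rates. For such spaces Bernig and Lytchak \cite{BL} showed that shortest curves have limit directions.

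In this paper we treat all isolated singularities, in all dimensions. Throughout, $X\subset\R^N$ is a compact subanalytic set and $\Sigma\subset X$ is a finite set such that
$$M=X\setminus\Sigma\ \text{ is a smooth submanifold of dimension $m\geq2$, dense in $X$.}$$
We give $M$ the restriction of a smooth Riemannian metric $g$ on $\R^N$. This includes all complex projective varieties with isolated singularities, with the Fubini--Study metric. Near $p\in\Sigma$ we use affine coordinates in which $p=0$ and $g(0)$ is Euclidean. We write $r=|x|$, and $L_\delta=X\cap\{r=\delta\}$ for the link.

A \emph{geodesic} is a unit speed solution of the geodesic equation in $M$; it need not be minimizing. It \emph{starts at} $p$ if it tends to $p$ as $t\downarrow0$. Our first theorem describes the family of these geodesics.

\begin{theorem}\label{thm:exp}
Let $p\in\Sigma$. There is $T_0>0$ with the following properties.
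\begin{enumerate}
\item[(a)] Every geodesic $\gamma$ starting at $p$ extends to $(0,T_0]$, and $\frac d{dt}r(\gamma(t))=1+O(1/|\log t|)$ uniformly in $\gamma$.
\item[(b)] The space $\cG_p$ of these geodesics is compact for uniform convergence. The map
$$\exp_p:\cG_p\times[0,T_0]\to X,\qquad(\gamma,t)\mapsto\gamma(t)$$
is continuous, and its image is a neighborhood of $p$.
\item[(c)] For small $\delta$, the map $\cG_p\to L_\delta$ sending a geodesic to its intersection with $L_\delta$ induces an isomorphism in \v Cech cohomology. The velocities at these intersections form a null set in $SM_{|L_\delta}$.
\end{enumerate}
\end{theorem}

Let $\Delta\ge0$ be the Friedrichs Laplacian of $M$, and let $\cD_s=(1+\Delta)^{-s/2}L^2(M)$ for $s\in\R$. A \emph{wave} is a solution of $(\partial_t^2+\Delta)u=0$ with Cauchy data in some $\cD_s$. We say that $u$ is \emph{$H^s$ along a geodesic} $\gamma$ if it is microlocally $H^s$ at the covectors $\pm(dt-\gamma'(t)^\flat)$ over $(t,\gamma(t))$. By H\"ormander's theorem \cite[\S26.1]{Hor} this does not depend on $t$. We say that $u$ is \emph{$H^s$ at} $(t_0,p)$ if $\Theta u\in H^s(\R;L^2(M))$ for a smooth cutoff $\Theta=\theta(t)\chi(x)$ equal to $1$ near $(t_0,p)$. Our main result is the following.

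\begin{theorem}\label{thm:waves}
Let $u$ be a wave, $p\in\Sigma$ and $t_0,s\in\R$. The following are equivalent.
\begin{enumerate}
\item[(i)] $u$ is $H^s$ along every geodesic arriving at $p$ at time $t_0$.
\item[(ii)] $u$ is $H^s$ at $(t_0,p)$.
\item[(iii)] $u$ is $H^s$ along every geodesic leaving $p$ at time $t_0$.
\end{enumerate}
\end{theorem}

For cones this is the diffractive theorem of \cite{MW}. A \emph{broken geodesic} is a continuous curve in $X$ which meets $\Sigma$ at a discrete set of times and is a geodesic in between. Theorems \ref{thm:exp}(a) and \ref{thm:waves} show that every $H^s$ singularity of a wave lies on a broken geodesic, defined for all times, along which the wave is nowhere $H^s$. This yields the Poisson relation.

\begin{theorem}\label{thm:poisson}
The spectrum of $\Delta$ consists of eigenvalues $\lambda_j^2$, and $\sum_je^{-it\lambda_j}$ is a distribution. It is smooth near every $T\neq0$ for which there is no $|T|$-periodic broken geodesic.
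\end{theorem}

The heart of the paper is the following Morawetz estimate.

\begin{theorem}\label{thm:morawetz}
Let $0<a<1$. There is $C$ such that for all $k\geq1$ and $u\in\cD_2$
$$\int_M\frac{|\nabla u|^2+k^2|u|^2}{(\dist(x,\Sigma)+k^{-1})^{a}}\ \leq\ C\left(\|(\Delta-k^2)u\|^2+k^2\|u\|^2\right).$$
\end{theorem}

In particular, a normalized eigenfunction with eigenvalue $k^2$ has mass $O(\delta^a)$ in the ball of radius $\delta\geq1/k$ around a singular point. The estimate fails for $a=1$, even at a smooth point.

We make no claim about singular sets of positive dimension, or about which of the outgoing rays carry the strongest singularities.

\subsection*{Main ideas, outline of the proofs}
We replace the dilation field of a cone by a vector field which exists on every $X$. Let $d_j$ be the distance to the $j$-skeleton of a Lipschitz stratification, so that $r=d_0\geq d_1\geq\dots\ge d_{m-1}$ near $p$. Around each point, $M$ contains a box with these side lengths. We construct a tangent field $\Xi$ whose derivative is, up to a bounded error, symmetric with eigenvalues $\log(1/d_j)$. Roughly speaking, its flow raises all distances to a power. On a configuration of boundedly many points such a motion is supplied by resolution of singularities. The finiteness principle for Lipschitz selections then gives a field on a full neighborhood of $p$.

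With $\ell=\log(1/r)$, the field $\xi=\Xi/\ell$ expands every tangent vector at a rate at least $1-o(1)$. This gives Theorem \ref{thm:exp}.

For waves this convexity is not enough. The commutator with $\Xi$ contains the term
$$\int\dv\Xi\ \big(|\nabla u|^2-u\Delta u\big),\qquad \dv\Xi\approx\log(1/J),\quad J=d_0\cdots d_{m-1}.$$
On a smooth manifold such a term is of lower order, by equipartition of energy. Here $J$ varies on scales far below the wavelength, where equipartition fails. In a Helmholtz resonator, for example, $|\nabla u|^2$ sits in the neck and $k^2u^2$ in the cavity. The term then has the size of the main term and the wrong sign.

To control it we note that a ball of one wavelength contains only $\ell^{O(1)}$ boxes. After normalization, $u^2J$ is therefore $\ell^{O(1)}$ wherever $u$ has mass, so there we may replace $\log(1/J)$ by $\log u^2$ with an error $O(\log\ell)$. The weight $\log u^2$ can be integrated by parts. In the necks the replacement has a cost, and we show that it is at most the gain from the large eigenvalues $\log(1/d_j)$. What remains is a positive term of size $\ell$ against errors of size $\log\ell$.

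Theorem \ref{thm:morawetz} shows that a ball of radius $k^{-c}$ carries only a fraction $k^{-c'}$ of the energy. Outside this ball the usual pseudodifferential calculus applies, with small polynomial losses. This gains a fixed fraction of a derivative, and Theorem \ref{thm:waves} follows by induction.

\subsection*{Structure of the paper}
We construct $\Xi$ in Section \ref{sec:field} and prove Theorem \ref{thm:exp} in Section \ref{sec:exp}. Section \ref{sec:cell} treats the divergence term. Theorem \ref{thm:morawetz} is proved in Section \ref{sec:morawetz}, and Theorems \ref{thm:waves} and \ref{thm:poisson} in Section \ref{sec:waves}. Section \ref{sec:examples} contains examples.

\subsection*{Further related work}
Diffraction was analyzed for exact cones in \cite{CT}, for edges in \cite{MVW} and for corners in \cite{Leb,Vas}. The Poisson relation on conic manifolds is due to Wunsch \cite{Wun}. Non-concentration of eigenfunctions in small balls is studied in \cite{BZ} on smooth manifolds and in \cite{ChT} on planar domains with corners. See \cite{GL} for geodesics passing close to a cusp, and \cite{Mosca} for harmonic functions on horns. The intrinsic distance of a subanalytic set need not be subanalytic \cite{Hardt}, and we do not use it.

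Multipliers built from expanding vector fields go back to Morawetz \cite{Mor}, and the multiplier $u\log u^2$ is familiar from logarithmic Sobolev inequalities. The finiteness principle is due to Shvartsman for affine subspaces and to Fefferman and Shvartsman \cite{FS} in general. It is also applied to definable families in \cite{LD}, for a different purpose. Theorem \ref{thm:exp}(c) is analogous to a result of \cite{NS} on gradient trajectories.

\section{The logarithmic dilation field}\label{sec:field}

Fix $p=0\in\Sigma$ and put $\ell=\log(1/r)$. We work in a ball $\{r\leq r_0\}$, which we shrink as needed. Implicit constants depend only on $X$ and $g$ unless stated otherwise. The metric $g$ differs from the Euclidean product $\langle\ ,\ \rangle$ by $O(r)$. Since $r\ell$ is bounded, exchanging the two in a quantity of size $O(\ell)$ causes a bounded error.

We use two standard properties of globally subanalytic sets \cite{BM,DM}. First, the number of connected components is bounded in any family. By the Cauchy--Crofton formula this gives
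\begin{equation}\label{eq:crofton}
\vol(M\cap B(x,s))\lesssim s^m,\qquad\vol_{m-1}(L_s)\lesssim s^{m-1}.
\end{equation}
Second, functions of one variable are polynomially bounded. Hence $M$ has \emph{polynomially bounded geometry}: for $x\in M$ the set $M\cap B(x,r^C)$ is a graph of small slope over $T_xM$, and the $j$-th derivatives of the orthogonal projection $\Pi_x$ onto $T_xM$ are $O(r^{-C_j})$. For the same reason we can fix $K\geq2$ such that
\begin{equation}\label{eq:K}
|\nabla^2\Pi|\lesssim r^{-K},\qquad|\Pi_x-\Pi_y|\lesssim\rho^{-K/2}|x-y|\quad\text{if }|x|,|y|\geq\rho.
\end{equation}

\subsection{Lipschitz stratifications}
We use Parusi\'nski's subanalytic version \cite{Par} of Mostowski's theorem \cite{Mos}. There are closed subanalytic sets $\Sigma\subset X^0\subset\dots\subset X^m=X$ such that each $S_j=X^j\setminus X^{j-1}$ is a $j$-dimensional submanifold or empty, and the following holds. Call a vector field \emph{stratified} if it is tangent to every $S_j$. If $j\geq1$ and $W$ is compact with $X^{j-1}\subset W\subset X^j$, then a Lipschitz stratified field on $W$ extends to one on $X^j$, and its Lipschitz constant grows by a bounded factor.

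Let $d_j=\dist(\cdot,X^j)$, so $d_0=r$ near $0$, and put $d_{-1}=\infty$. Starting from $W=X^{j-1}\cup\{y\}$, and extending successively to $X$ and then to $\R^N$, we obtain:
\begin{itemize}
\item[(L)] For $y\in S_j$ and $e\in T_yS_j$ there is a stratified field $V$ on $\R^N$ with $V(y)=e$ and $\Lip V\lesssim|e|/d_{j-1}(y)$.
\end{itemize}
The flow of a Lipschitz stratified field $V$ preserves each $X^i$, so
\begin{equation}\label{eq:Vd}
|Vd_i|\leq\Lip(V)\,d_i.
\end{equation}

For $x\in X$ choose, measurably in $x$, a nearest point $x_j\in X^j$. If $d_j(x)<d_{j-1}(x)$ then $x_j\in S_j$, and we let $P_j(x)$ be the orthogonal projection onto $T_{x_j}S_j$. Put
$$P(x,s)=P_j(x)\quad\text{for }d_j(x)\leq s<d_{j-1}(x),\qquad P^\perp=I-P.$$
Thus $P(x,s)$ projects to the directions in which $X$ can be translated at scale $s$. Define
$$A(x)=\int_{r^K}^1P^\perp(x,s)\,\frac{ds}s,\qquad\vp(x)=\sum_{j=0}^{m-1}\log\frac1{\max(d_j,r^K)}.$$
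Since $P(x,s)=0$ for $s\geq r$, we have $\ell I\leq A\leq K\ell I$. Also $m\ell\leq\vp\leq mK\ell$.

\begin{proposition}\label{prop:field}
Near $0$ there is a smooth vector field $\Xi$ on $M$, with $j$-th derivatives $O(r^{-C_j})$, such that
$$\Xi=\ell x+O(r),\qquad D_v\Xi=Av+O(|v|)\ \text{ for }v\in T_xM,\qquad\dv\Xi=\vp+O(1).$$
\end{proposition}

Here $D$ is the derivative of $\Xi$ as a map to $\R^N$. It follows that $\xi=\Xi/\ell$ satisfies
\begin{equation}\label{eq:xi}
\xi=x+O\Big(\frac r\ell\Big),\quad\tfrac12(L_\xi g)(v,v)=\frac{\langle Av,v\rangle+O(|v|^2)}\ell,\quad\dv\xi=\frac{\vp+O(1)}\ell.
\end{equation}

\subsection{A model field}
We first construct a field with the right derivative, ignoring tangency. Let $\varrho_s$ be a standard mollifier supported in $B(0,s)$. On $\R^N$ put
$$Q_s=\tfrac12\max\{d_i^2:\ d_i\leq2s\},\qquad Z_s=\nabla(Q_s*\varrho_s),\qquad\Xi_0=\int_0^1Z_s\,\frac{ds}s,$$
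where $\max\emptyset=0$. Since $0\leq Q_s\leq2s^2$, we have $|D^iZ_s|\lesssim s^{1-i}$.

\begin{lemma}\label{lem:model}
For $x\in X$ near $0$ we have $\int_0^1|DZ_s(x)-P^\perp(x,s)|\,\frac{ds}s\lesssim1$.
\end{lemma}
\begin{proof}
Fix $j$ and a small constant $c$, and put $d=d_{j-1}(x)$, or $d=1$ if $j=0$. It suffices to treat the range $d_j(x)\leq s\leq cd$, because the remaining values of $s$ have bounded measure $ds/s$. In this range $Q_s=\frac12d_j^2$ on $B(x,s)$. For $j=0$ this gives $DZ_s(x)=I$.

Let $j\geq1$ and $E=T_{x_j}S_j$. Apply (L) to an orthonormal basis $e_1,\dots,e_j$ of $E$, and let $\phi^1,\dots,\phi^j$ be the flows. Define
$$\Psi\Big(\sum t_ie_i+z\Big)=\phi^1_{t_1}\circ\dots\circ\phi^j_{t_j}(x_j+z),\qquad z\in E^\perp.$$
On $B(0,8s)$ the map $\Psi-\mathrm{id}$ has Lipschitz constant $O(s/d)$. So $\Psi$ is bi-Lipschitz there, and its image contains $B(x_j,4s)$. The flows preserve $X^j$, so in this ball $\Psi^{-1}(X^j)=E+F$, where
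$$F=\{z\in E^\perp:\ |z|<8cd,\ x_j+z\in X^j\}.$$
The set $F$ contains $0$ and is finite because $\dim X^j\leq j$. Its cardinality is therefore bounded independently of $x$. On $B(x,s)$ we obtain
$$|d_j-\dist(\cdot,x_j+E)|\lesssim s\,b(s),\qquad b(s)=\frac sd+\sum_{z\in F,\ |z|\leq8s}\frac{|z|}s.$$
The Hessian of $\frac12\dist(\cdot,x_j+E)^2$ is $P_j^\perp(x)$. Hence $|DZ_s(x)-P_j^\perp(x)|\lesssim b(s)$, and $\int_0^{cd}b(s)\frac{ds}s\lesssim1$.
\end{proof}

\begin{lemma}\label{lem:increment}
For distinct $x,y\in X$ near $0$ there is a stratified field $V_{xy}$ with $\Lip V_{xy}\lesssim1$ such that, with $s=|x-y|$,
$$\Xi_0(y)-\Xi_0(x)=\log(1/s)\,(y-x)+V_{xy}(x)+O(s).$$
\end{lemma}
\begin{proof}
The scales below $s$ contribute $O(s)$. On the other scales we use Taylor's formula and Lemma \ref{lem:model}. This gives
$$\Xi_0(y)-\Xi_0(x)=\log(1/s)(y-x)-\sum_{j\geq1}\log^+\!\Big(\frac{d_{j-1}}{\mu_j}\Big)P_j(x)(y-x)+O(s),$$
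where $d_i=d_i(x)$ and $\mu_j=\max(s,d_j)$. The terms with $d_{j-1}\leq2\mu_j$ are $O(s)$. By (L), each other term is the value at $x_j$ of a stratified field with Lipschitz constant
$$\lesssim\frac s{d_{j-1}}\log\frac{d_{j-1}}{\mu_j}\leq\frac s{\mu_j}\leq1.$$
The values of this field at $x_j$ and at $x$ differ by $O(sd_j/\mu_j)=O(s)$. Let $V_{xy}$ be minus the sum of these fields.
\end{proof}

\subsection{Making the field tangent}
Let $X'=X\cap\{r\leq r_0\}$. Write $T_x=T_xM$ for $x\in X'\setminus\{0\}$, and $T_0=\{0\}$ at the singular point.

\begin{lemma}\label{lem:finite}
For every set $S\subset X'$ of at most $n$ points there are vectors $\vartheta(x)\in T_x$, $x\in S$, such that for distinct $x,y\in S$
$$\Big|\vartheta(y)-\vartheta(x)-\log\frac1{|x-y|}\,(y-x)\Big|\leq C_n|x-y|.$$
\end{lemma}
\begin{proof}
Consider the finite family of functions on $(X')^n$ consisting of the coordinates of the $n$ points and of their differences. By the uniformization theorem and reduction to normal crossings \cite[Theorem 0.1 and \S4]{BM}, $(X')^n$ is the image of a compact analytic manifold under an analytic map, such that locally each function $f$ of the family pulls back to zero or to a unit times a monomial. We may use finitely many charts $\{|u_i|<1\}$ whose halves $\{|u_i|\leq\frac12\}$ still cover.

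Let $u$ be a point of such a half lying over the given configuration. Move it along the path $u_i(t)=\operatorname{sign}(u_i)|u_i|^{1-t}$. If $f(u)=0$ then $f$ vanishes along the path. Otherwise, at $t=0$,
$$\tfrac d{dt}f=f\log(1/|f|)+O(|f|).$$
Let $\vartheta(x)$ be the velocity of the point $x$. It lies in $T_x$, since $x$ moves in $X$ and the point $0$ does not move. If $f$ is a coordinate of $y-x$, then $|f|\log(|x-y|/|f|)\leq|x-y|$, and the estimate follows.
\end{proof}

We use the finiteness principle in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{FS}}]\label{thm:FS}
Let $\mathcal F$ assign a nonempty compact convex subset of $\R^N$ to each point of a metric space. Suppose that on every set of at most $2^N$ points $\mathcal F$ has a selection with Lipschitz constant at most $L$. Then $\mathcal F$ has a selection with Lipschitz constant at most $C_NL$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:field}]
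Let $S\subset X'$ consist of $0$ and at most $2^N$ other points. Choose a spanning tree of $S$ of minimal total length, rooted at $0$. For $x\in S$ put
$$\Xi_S(x)=\vartheta(x)+\sum V_{yz}(x)\ \in T_x,$$
where the sum runs over the edges $(y,z)$ of the path from $0$ to $x$. By Lemmas \ref{lem:increment} and \ref{lem:finite}, $\Xi_S-\Xi_0$ changes by $O(|y-z|)$ along each edge $(y,z)$. By minimality, every edge on the path between two points of $S$ is at most as long as their distance. So $\Xi_S-\Xi_0$ has bounded Lipschitz constant on $S$. Its value at $0$ is $-\Xi_0(0)$, so it is bounded by a constant $C_1$.

Apply Theorem \ref{thm:FS} to $\mathcal F(x)=(T_x-\Xi_0(x))\cap\overline B(0,C_1)$. We get a Lipschitz map $\eta$ on $X'$, which we extend to $\R^N$, with $\Xi_0(x)+\eta(x)\in T_x$. By Lemma \ref{lem:increment} for the pair $(0,x)$, this tangent field is $\ell x+O(r)$.

We now smooth it. Fix a smooth function $\beta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
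$$\widetilde\Xi(x)=\int_0^1\beta(s/r^K)Z_s(x)\,\frac{ds}s+(\eta*\varrho_{r^K})(x).$$
This is smooth away from $0$, with polynomially bounded derivatives. On $M$ we have, using Lemma \ref{lem:model},
$$\widetilde\Xi=\Xi_0+\eta+O(r^K),\qquad D\widetilde\Xi=A+O(1),\qquad D^2\widetilde\Xi=O(r^{-K}).$$
Hence the normal part $\Pi^\perp\widetilde\Xi$ is $O(r^K)$. By \eqref{eq:K} its second derivatives along $M$ are $O(r^{-K})$. Taylor's formula at distance $r^K$ shows that its first derivatives are $O(1)$. So $\Xi=\Pi\widetilde\Xi$ has the first two properties, and $\dv\Xi=\tr(\Pi A)+O(1)$.

Finally, (L) gives $|\Pi_x^\perp P_j(x)|\lesssim d_j/d_{j-1}$, so $\tr(\Pi P_j^\perp)=m-j+O(d_j/d_{j-1})$. The error has bounded integral over $[d_j,d_{j-1})$ with respect to $ds/s$. On this interval, $m-j$ is the number of $i<m$ with $d_i\leq s$. Therefore $\tr(\Pi A)=\vp+O(1)$.
\end{proof}

\section{The exponential map}\label{sec:exp}

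Let $H$ be the generator of the geodesic flow on $SM$, and let $\sigma(x,v)=g(\xi(x),v)$. By \eqref{eq:xi},
\begin{equation}\label{eq:sigma}
1-C/\ell\leq H\sigma\leq C,\qquad\sigma=r\,Hr+O(r/\ell),\qquad|Hr|\leq1+Cr.
\end{equation}
We shrink $r_0$ so that the relative errors here are below $1/100$, and from now on put $T_0=r_0/2$. Since $\xi r>0$, the set $M\cap\{r\leq r_0\}$ is a product $L_{r_0}\times(0,r_0]$.

\begin{lemma}\label{lem:geod}
Part (a) of Theorem \ref{thm:exp} holds. The broken geodesics on a given compact interval form a compact set for uniform convergence, and their velocities converge at all times at which the limit lies in $M$.
\end{lemma}
\begin{proof}
Along a geodesic starting at $p$ we have $r\leq t+O(t^2)$ and $\sigma\to0$ as $t\to0$. So \eqref{eq:sigma} gives $\sigma\geq t-O(t/|\log t|)$, and then $Hr=1+O(1/|\log t|)$. In particular the geodesic cannot return to $\Sigma$ before time $T_0$.

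Along a broken geodesic near $p$, the function $\sigma$, extended by $0$ at $p$, is continuous and increases at a rate close to $1$ or larger. So each stay in $\{r\leq\delta\}$ lasts at most $3\delta$. A uniform limit of broken geodesics therefore does not rest at $\Sigma$. Where it lies in $M$ it is a geodesic, and the convergence is smooth. Its excursions from $\Sigma$ back to $\Sigma$ have length bounded below, so it is a broken geodesic. Compactness follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:exp}}
Let
$$\mathcal C=\{(x,v)\in SM:\ r\leq r_0,\ \sigma\geq r/2\},\qquad\mathcal C_\delta=\mathcal C\cap\{r=\delta\}.$$
These are bundles of closed spherical caps, so the maps $L_\delta\leftarrow\mathcal C_\delta\hookrightarrow\mathcal C$ are homotopy equivalences. The function $\sigma-r/2$ increases along the flow, and $Hr\geq1/3$ on $\mathcal C$. For $\delta'<\delta\leq T_0/2$ the flow therefore defines an embedding $\mathcal C_{\delta'}\to\mathcal C_\delta$. It is homotopic in $\mathcal C$ to the inclusion, so it is a homotopy equivalence.

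As $\delta'\downarrow0$, the images form a decreasing family of compact subsets of $\mathcal C_\delta$. Their intersection $\Gamma$ consists exactly of the velocities at $L_\delta$ of the geodesics starting at $p$. The bijection $\Gamma\to\cG_p$ is continuous, by continuity of the flow on $\{r\geq\delta'\}$ and by (a) on $\{r\leq\delta'\}$. So it is a homeomorphism, $\cG_p$ is compact and $\exp_p$ is continuous.

All inclusions between the images are homotopy equivalences. By continuity of \v Cech cohomology, $H^*(L_\delta)\to\check H^*(\Gamma)$ is an isomorphism. If $\Gamma\to L_\delta$ missed a point, it would annihilate the top class mod $2$ of a component of $L_\delta$. So it is onto, which completes (b).

Finally, the embeddings preserve the flux of the Liouville measure. The flux through $\mathcal C_{\delta'}$ is $O(\delta'^{\,m-1})$ by \eqref{eq:crofton}, so $\Gamma$ is a null set.\qed

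\section{The divergence term at the scale of a wavelength}\label{sec:cell}

In this section and the next, functions are real and integrals are taken over subsets of $M$. For a compactly supported Lipschitz vector field $V$ on $M$, $u\in H^2_{\rm loc}$ and $w\in H^1_{\rm loc}$, integration by parts gives
\begin{equation}\label{eq:rellich}
\int\nabla(Vu)\cdot\nabla w+\int\Delta u\;Vw=\int\big(L_Vg-(\dv V)g\big)(\nabla u,\nabla w).
\end{equation}
Taking $w=Vu$ we get, with $L^2$ norms over the support of $V$,
\begin{equation}\label{eq:nirenberg}
\|\nabla(Vu)\|\lesssim\|V\|_\infty\|\Delta u\|+\|\nabla V\|_\infty\|\nabla u\|.
\end{equation}
No curvature bound enters these formulas.

\begin{proposition}\label{prop:cell}
Let $z\in\R^N$, $\rho=|z|\leq r_0/2$, $0<\lambda\leq\rho/20$ and $B=B(z,\lambda)$. Let $\chi$ be supported in $B$, with $0\leq\chi\leq1$ and $|\nabla\chi|\leq1/\lambda$. Then for $u\in H^2_{\rm loc}(M)$
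\begin{multline*}
\int\vp\,\big(\nabla(\chi u)\cdot\nabla u-\chi u\Delta u\big)\leq2\int\chi\big(\langle A\nabla u,\nabla u\rangle-\ell|\nabla u|^2\big)\\
+C\log\ell(z)\int_{5B}\big(\lambda^{-2}u^2+|\nabla u|^2+\lambda^2|\Delta u|^2\big).
\end{multline*}
\end{proposition}

The rest of the section is the proof. By density we may assume that $u$ is smooth, and we normalize
\begin{equation}\label{eq:norm}
\int_{5B}\big(u^2+\lambda^2|\nabla u|^2+\lambda^4|\Delta u|^2\big)=1.
\end{equation}
On $5B$ we have $\ell=\ell(z)+O(1)$, and in error terms we write $\ell$ for $\ell(z)$. Put
$$I(F)=\int F\,\big(\nabla(\chi u)\cdot\nabla u-\chi u\Delta u\big).$$
Then $I(1)=0$ and $|I(F)|\lesssim\lambda^{-2}\sup_B|F|$. Let $\eps=\rho^K$. If $\lambda\leq\eps$, then $\vp$ is constant on $B$ up to $O(1)$, and we are done since $A\geq\ell I$. So assume $\lambda>\eps$, and put
$$\hat d_j=\min(\max(d_j,\eps),\lambda),\qquad J=\hat d_0\cdots\hat d_{m-1}.$$
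The functions $\max(d_j,\lambda)$ vary by a bounded factor on $B$. Hence
\begin{equation}\label{eq:phiJ}
\vp=\log(1/J)+\mathrm{const}+O(1)\quad\text{on }B.
\end{equation}
We divide $M\cap5B$ into $O(\ell^m)$ \emph{dyadic pieces}
$$\Omega=\{s_j/2<\hat d_j\leq s_j\text{ for all }j\},\qquad\lambda=s_0\geq\dots\geq s_{m-1},\quad s_j\in\{\lambda,\tfrac\lambda2,\tfrac\lambda4,\dots\}.$$

\subsection{Volume and non-concentration}
The first two lemmas show that $J$ is the natural unit of volume.

\begin{lemma}\label{lem:volume}
$\int_{5B}J^{-1}\lesssim\ell^m$.
\end{lemma}
\begin{proof}
We must show that $\vol\Omega\lesssim s_0\cdots s_{m-1}$ for each dyadic piece. For $C\geq5$ let $N_j(C)$ be the set of $x\in B(z,C\lambda)$ with $d_i(x)\leq Cs_i$ for all $i\leq j$ such that $s_i<\lambda$. We claim that $N_j(C)$ is covered by $O_C(s_0\cdots s_{j-1}/s_j^j)$ balls of radius $s_j$. Since $\Omega\subset N_{m-1}(5)$, this and \eqref{eq:crofton} suffice.

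The claim is clear if $s_j=\lambda$. Otherwise $N_j(C)$ lies within distance $Cs_j$ of $Y=X^j\cap N_{j-1}(2C)$. We use Ivanov's inequality \cite[Chapter 3]{YC}: a bounded set $Y$ is covered by $O(\sum_iV_i(Y)s^{-i})$ balls of radius $s$, where $V_i(Y)$ is the integral, over the affine subspaces of codimension $i$, of the number of components of their intersection with $Y$.

In our case these numbers of components are bounded. So $V_0(Y)\lesssim1$, and $V_i(Y)$ is at most a constant times the largest volume of a projection of $Y$ to an $i$-plane. This vanishes for $i>j$. For $1\leq i\leq j$ it is $O(s_0\cdots s_{i-1})$, by the inductive hypothesis for $N_{i-1}(2C)\supset Y$. With $s=s_j$ the term $i=j$ dominates, which proves the claim.
\end{proof}

\begin{lemma}\label{lem:entropy}
$\int_Bu^2\log^2(u^2J)\lesssim(\log\ell)^2$.
\end{lemma}
\begin{proof}
Where $u^2J<\ell^{-2m}$ the integrand is $\lesssim(u^2J)^{1/2}/J\leq\ell^{-m}/J$, and Lemma \ref{lem:volume} applies. Where $\ell^{-2m}\leq u^2J\leq1$ we use \eqref{eq:norm}. For the rest it suffices to prove, for each dyadic piece intersected with $B$, again denoted $\Omega$, that
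\begin{equation}\label{eq:weak}
\int_{\Omega\cap\{u^2J>T\}}u^2\lesssim T^{-2/m}\qquad(T\geq1).
\end{equation}
Indeed, the remaining integral is then $\lesssim\int_1^\infty\min(1,\ell^mT^{-2/m})\log T\,\frac{dT}T\lesssim(\log\ell)^2$.

\emph{Step 1: vector fields.} For $y\in\Omega$ and $1\leq j\leq m$ there is a $j$-dimensional space $\mathcal V_j(y)$ of fields on $\R^N$, tangent to $M$ in $5B$, with
$$\Lip V\lesssim|V(y)|/s_{j-1}\qquad(V\in\mathcal V_j(y)).$$
If $d_{j-1}(y)\leq\eps$, use extensions of the fields $x\mapsto\Pi_xe$, $e\in T_yM$, and \eqref{eq:K}. Otherwise $s_{j-1}\leq2d_{j-1}(y)$. Take the least $i\geq j$ with $d_i(y)\leq c_1d_{i-1}(y)$, where $c_1$ is a small constant; it exists since $d_m(y)=0$. Then $d_{i-1}(y)\gtrsim s_{j-1}$. The fields given by (L) for $j$ orthonormal vectors at the nearest point of $X^i$ are almost orthonormal at $y$, and we take their span.

\emph{Step 2: averaging over boxes.} Let $c$ be a small constant. For each $j$ choose a maximal $cs_{j-1}$-separated subset of $\Omega$. Given $x\in\Omega$, let $y^j$ be a nearest point of the $j$-th set. Choose successively $V_j\in\mathcal V_j(y^j)$, depending only on $y^1,\dots,y^j$, so that the vectors $e_j=V_j(y^j)$ are orthonormal. With $\phi^j$ the flow of $V_j$, and $0<\tau\leq c$, put
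$$\Phi_t(x)=\phi^1_{s_0t_1}\circ\dots\circ\phi^m_{s_{m-1}t_m}(x)\in M\cap5B,\qquad t\in[0,\tau]^m.$$
Each factor differs from the identity by a map with Lipschitz constant $O(c)$. While the point follows $V_j$ it is within $O(cs_{j-1})$ of $y^j$, so its velocity is $e_j+O(c)$. For fixed $x$, the point $\Phi_t(x)$ is therefore a uniformly bi-Lipschitz function of $(s_0t_1,\dots,s_{m-1}t_m)$. Hence the average $\bar u(x)$ of $u(\Phi_t(x))$ over $t$ satisfies
\begin{equation}\label{eq:ubar}
\bar u^2J\leq C\tau^{-m}.
\end{equation}

For fixed $t$, the map $\Phi_t:\Omega\to M$ is piecewise uniformly bi-Lipschitz, and it has bounded multiplicity. Indeed, the image point is within $O(s_0)$ of $y^1$, which leaves boundedly many choices for $y^1$. Given $y^1$ we can undo the flow of $V_1$. The result is within $O(s_1)$ of $y^2$, and so on. Integrating $\nabla u$ along the flows, whose intermediate points are again of the form $\Phi_{t'}(x)$, we obtain
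$$\|u-\bar u\|_{L^2(\Omega)}\lesssim\tau\lambda\|\nabla u\|_{L^2(5B)}\leq\tau.$$
By \eqref{eq:ubar}, $|u|\leq2|u-\bar u|$ wherever $u^2J>4C\tau^{-m}$. This proves \eqref{eq:weak} for large $T$; for bounded $T$ it is trivial.
\end{proof}

\subsection{The energy where $u$ is small}
Put $\tau=\ell(z)^{-m-1}$, and for $\eps\leq s\leq\lambda$ define the thresholds
$$q_s=\tau\,\frac s\lambda\,J^{-1/2}.$$
By Lemma \ref{lem:volume},
\begin{equation}\label{eq:q}
\|q_s\|_{L^2(5B)}\lesssim\frac s{\lambda\ell}.
\end{equation}
The next lemma says that where $|u|<q_s$, the energy lies in the directions which are thinner than $s$.

\begin{lemma}\label{lem:neck}
$\displaystyle\int_\eps^\lambda\int_{B\cap\{|u|<q_s\}}|P(x,s)\nabla u|^2\ \frac{ds}s\lesssim\lambda^{-2}$.
\end{lemma}
\begin{proof}
For $d_j(x)\leq s<d_{j-1}(x)$ put $b(x,s)=\rho+s/d_{j-1}(x)$. Then $\int_\eps^\lambda b(x,s)\frac{ds}s\lesssim1$. Since $\log(\lambda/\eps)\lesssim\ell$, it suffices to prove for fixed $s$, with $q=q_s$, that
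\begin{equation}\label{eq:neck}
\int_{B\cap\{|u|<q\}}|P(x,s)\nabla u|^2\lesssim\frac1{\lambda^2\ell}+\int_Bb\,|\nabla u|^2.
\end{equation}
For a large constant $C_1$ and $j\geq1$ let $Y_j=\{x\in M\cap B:\ d_j\leq s,\ d_{j-1}\geq C_1s\}$. Outside these sets $b\gtrsim1$, so there is nothing to prove.

Choose a maximal $s$-separated subset of $Y_j$. For a point $y$ of it, let $V_1,\dots,V_j$ be the fields given by (L) for an orthonormal basis of $T_{y_j}S_j$. If $x\in Y_j\cap B(y,s)$ then $|x_j-y_j|\leq3s$. So the $V_i(x_j)$ form an almost orthonormal basis of $T_{x_j}S_j$, and they differ from the $V_i(x)$ by $O(s/d_{j-1})$. Hence
\begin{equation}\label{eq:PV}
|P(x,s)\nabla u|^2\lesssim\sum_i|V_iu|^2+b\,|\nabla u|^2\quad\text{on }Y_j\cap B(y,s).
\end{equation}

Let $W$ be one of the $V_i$, multiplied by a cutoff which equals $1$ on $B(y,s)$ and is supported in $B'=B(y,2s)$. Then $W$ is stratified, $|W|\lesssim1$ and $\Lip W\lesssim1/s$. By \eqref{eq:Vd}, $|Wq|\lesssim q/s$. Choose a smooth nondecreasing function $\theta$ such that $\theta'$ has compact support and equals $1$ on $[-1,1]$. The function $U=q\,\theta(u/q)$ satisfies
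$$|U|\lesssim q,\qquad WU=\theta'(u/q)\,Wu+O(q/s).$$
Multiply the last identity by $Wu$ and integrate by parts along $W$. Using \eqref{eq:nirenberg} we get
\begin{align*}
\int\theta'(u/q)|Wu|^2&\lesssim\int_{B'}q\,\big(|\nabla(Wu)|+s^{-1}|\nabla u|\big)\\
&\lesssim\|q\|_{L^2(B')}\big(\|\Delta u\|_{L^2(B')}+s^{-1}\|\nabla u\|_{L^2(B')}\big).
\end{align*}
The balls $B'$ have bounded overlap. By the Cauchy--Schwarz inequality, \eqref{eq:norm} and \eqref{eq:q}, the sum over all $y$ is $\lesssim\frac s{\lambda\ell}\cdot\frac1{\lambda s}$. With \eqref{eq:PV} this gives \eqref{eq:neck}.
\end{proof}

\subsection*{Proof of Proposition \ref{prop:cell}}
Write $\log(1/J)=F_1+F_2$, where
$$F_1=\log(u^2+q_\eps^2),\qquad F_2=-\log\big(u^2J+\tau^2\eps^2/\lambda^2\big).$$
By \eqref{eq:phiJ}, $I(\vp)=I(F_1)+I(F_2)+O(\lambda^{-2})$. We have $|\nabla q_\eps|\lesssim q_\eps/\eps$. Integration by parts and \eqref{eq:q} therefore give
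$$I(F_1)=-\int\chi\,\frac{2u^2|\nabla u|^2+2uq_\eps\nabla q_\eps\cdot\nabla u}{u^2+q_\eps^2}\leq\int\chi|\nabla q_\eps||\nabla u|\lesssim\lambda^{-2}.$$
Next, $|F_2|\leq|\log(u^2J)|+1$, so $\|F_2u\|_{L^2(B)}\lesssim\log\ell$ by Lemma \ref{lem:entropy}. Hence
$$I(F_2)=\int\chi F_2|\nabla u|^2+O(\lambda^{-2}\log\ell).$$
Put $s_*=\lambda|u|J^{1/2}/\tau$, so that $|u|<q_s$ if and only if $s>s_*$. Then
$$F_2=2\log\frac1\tau+\log\frac{\lambda^2}{s_*^2+\eps^2}\leq2\log\frac1\tau+2\int_\eps^\lambda\mathbf 1_{\{|u|<q_s\}}\frac{ds}s.$$
Under the last integral we split $\nabla u$ into $P(x,s)\nabla u$ and $P^\perp(x,s)\nabla u$. Lemma \ref{lem:neck} gives
$$\int\chi F_2|\nabla u|^2\leq2\int\chi\int_\eps^\lambda|P^\perp(x,s)\nabla u|^2\,\frac{ds}s+C\lambda^{-2}\log\ell.$$
Finally $\lambda\leq r$ on $B$, and $P^\perp(x,s)=I$ for $s\geq r$. So the inner integral is at most $\langle A\nabla u,\nabla u\rangle-\ell|\nabla u|^2+C|\nabla u|^2$.\qed

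\section{The Morawetz estimate}\label{sec:morawetz}

Proposition \ref{prop:cell} does not apply to balls containing the singular point. We first show that a ball around $0$ which is much smaller than the wavelength is negligible. By \eqref{eq:crofton} and $m\geq2$, the set $\Sigma$ has capacity zero. So $\cD_1$ consists of all $u\in L^2$ with $\nabla u\in L^2$.

\begin{lemma}\label{lem:center}
There is $\alpha>0$ such that for small $h$, $0<\lambda\leq h$ and $u\in\cD_2$
$$\int_{r<\lambda}\Big(|\nabla u|^2+\frac{|u||\nabla u|}\lambda+|u\Delta u|\Big)\lesssim\Big(\frac\lambda h\Big)^\alpha\mathcal E,$$
where $\mathcal E=\int_{r<2h}\big(h^{-2}u^2+|\nabla u|^2+h^2|\Delta u|^2\big)$.
\end{lemma}
\begin{proof}
Fix $b\in[0,2]$ with $b<m$. By \eqref{eq:xi}, $\dv(r^{-b}\xi)\geq(m-b-C/\ell)r^{-b}$. Apply the divergence theorem to $v^2r^{-b}\xi$ on $\{\eps<r<s\}$. The inner boundary term has a favorable sign, so letting $\eps\to0$ gives, for almost all small $s$, the Hardy inequality
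\begin{equation}\label{eq:hardy}
\int_{r<s}r^{-b}v^2\lesssim_b\int_{r<s}r^{2-b}|\nabla v|^2+s^{1-b}\int_{L_s}v^2.
\end{equation}
Taking $v=u$ and averaging over $s\in(h,2h)$, we get
\begin{equation}\label{eq:mass}
\lambda^{-2}\int_{r<\lambda}u^2\lesssim_b(h/\lambda)^{2-b}\,\mathcal E.
\end{equation}

For almost all $s<h$, and $c$ locally constant on $\{0<r\leq s\}$, Green's formula reads
$$\int_{r<s}|\nabla u|^2=\int_{r<s}(u-c)\Delta u+\int_{L_s}(u-c)\partial_\nu u.$$
If $m\geq3$, take $c=0$ and $F(s)=\int_{r<s}(|\nabla u|^2+r^{-2}u^2)$, and use \eqref{eq:hardy} with $b=2$. If $m=2$, take $F(s)=\int_{r<s}|\nabla u|^2$. In this case each component of $\{0<r\leq s\}$ meets $L_s$ in one circle, of length $O(s)$, and we let $c$ be the mean of $u$ on that circle. Then $\int_{L_s}(u-c)^2\lesssim s^2F'(s)$, and we use \eqref{eq:hardy} with $b=0$ and $v=u-c$. In both cases we obtain
$$F(s)\leq C\,sF'(s)+Cs^2\int_{r<h}|\Delta u|^2,$$
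where we may assume $C\geq1$. Integrating from $\lambda$ to $h$ gives $F(\lambda)\lesssim(\lambda/h)^{1/C}\mathcal E$. Now use \eqref{eq:mass} with $2-b=1/(2C)$ and the Cauchy--Schwarz inequality.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:morawetz}}
We may assume that $u$ is real and $h=1/k$ is small, and consider one point $p=0$ of $\Sigma$. Put
$$f=(\Delta-k^2)u,\qquad E=\|f\|^2+k^2\|u\|^2,\qquad e=k^2u^2+|\nabla u|^2+h^2|\Delta u|^2.$$
Then $\int e\lesssim E$. Let $R\geq1$ and $0<\kappa\leq1/21$ be constants to be chosen. Let $\theta(r)$ be a cutoff equal to $1$ near $0$ and supported in $\{r<r_0/4\}$, and put
$$w=(r+Rh)^{-a},\qquad\omega=\theta w,\qquad\cI=\int_{r<r_0}we.$$
It suffices to show $\cI\lesssim E$. Call a term \emph{small} if its absolute value is at most
\begin{equation}\label{eq:small}
CE+C(\kappa^\alpha+R^{-1})\,\cI+C\kappa^{-2}\int_{r<r_0}\frac{\log\ell}\ell\,we,
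\end{equation}
with $C$ independent of $u,h,R,\kappa$. We will use that $|\nabla\omega|+|\nabla(r\omega')|\lesssim1+w/(Rh)$.

\emph{Step 1: the commutator.} Apply \eqref{eq:rellich} to the field $Y=\omega\xi$, with both functions equal to $u$. This is allowed because the fields $\beta(r/\eps)Y$ have derivatives bounded uniformly as $\eps\to0$. Using also $2\int u\,Yu=-\int u^2\dv Y$, we get
$$\int f\,(2Yu+u\dv Y)=\int(L_Yg)(\nabla u,\nabla u)-\int\dv Y\,\big(|\nabla u|^2-u\Delta u\big).$$
The left side is $O(E)$, since $|Y|\lesssim1$ and $|\dv Y|\lesssim k$. By \eqref{eq:xi},
\begin{align*}
(L_Yg)(\nabla u,\nabla u)&\geq\frac{2\omega}\ell\langle A\nabla u,\nabla u\rangle-2a\omega|\nabla u|^2-C\Big(1+\frac\omega\ell\Big)|\nabla u|^2,\\
\dv Y&=\frac{\omega\vp}\ell+r\omega'+O\Big(1+\frac\omega\ell\Big).
\end{align*}
The term $\int r\omega'(|\nabla u|^2-u\Delta u)=-\int u\nabla(r\omega')\cdot\nabla u$ is small. Hence
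\begin{equation}\label{eq:step1}
\int\frac{2\omega}\ell\langle A\nabla u,\nabla u\rangle-2a\int\omega|\nabla u|^2\leq\mathcal T+\text{small},\quad\mathcal T=\int\frac{\omega\vp}\ell\big(|\nabla u|^2-u\Delta u\big).
\end{equation}

\emph{Step 2: the divergence term.} Let $\lambda=\kappa h$. Take a partition of unity $\{\chi_B\}$ on $\R^N$, subordinate to balls $B=B(z,\lambda)$ centered on a lattice of mesh comparable to $\lambda$, with $|\nabla\chi_B|\lesssim1/\lambda$. Let $\chi_*$ be the sum of the $\chi_B$ with $|z|\geq20\lambda$. It vanishes for $r\leq19\lambda$ and equals $1$ for $r\geq21\lambda$. For these $B$, apply Proposition \ref{prop:cell} to $\chi_B\omega/\ell$, divided by a constant multiple of $w(z)/\ell(z)$. Multiplying back and summing, we get with $\chi=\chi_*\omega/\ell$
$$\int\vp\,\big(\nabla(\chi u)\cdot\nabla u-\chi u\Delta u\big)\leq\int\frac{2\omega}\ell\big(\langle A\nabla u,\nabla u\rangle-\ell|\nabla u|^2\big)+\text{small}.$$
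On the right we dropped $\chi_*$, using $A\geq\ell I$. The left side differs from $\mathcal T$ by
$$\int(1-\chi_*)\frac{\omega\vp}\ell\big(|\nabla u|^2-u\Delta u\big)-\int\vp\,u\,\nabla\chi\cdot\nabla u.$$
Recall that $\vp\lesssim\ell$, and that $w$ is comparable to a constant on $\{r<2h\}$. By Lemma \ref{lem:center}, the terms containing $1-\chi_*$ or $\nabla\chi_*$ are $O(\kappa^\alpha\cI)$. The term containing $\nabla\omega$ is $O(E+\cI/R)$. The term containing $\nabla(1/\ell)$ is $O(\kappa^{-1}\int\omega e/\ell)$, since it is supported in $\{r\geq19\lambda\}$. All of these are small, so \eqref{eq:step1} becomes
\begin{equation}\label{eq:step2}
2(1-a)\int\omega|\nabla u|^2\leq\text{small}.
\end{equation}

\emph{Step 3: absorption.} Testing the equation against $\omega u$ gives $k^2\int\omega u^2=\int\omega|\nabla u|^2+\text{small}$. Also $h^2|\Delta u|^2\leq2k^2u^2+2h^2f^2$. So by \eqref{eq:step2}, $\cI$ itself is bounded by \eqref{eq:small}, with $C$ depending on $a$. Fix $\kappa$ and $R$ so that the second term of \eqref{eq:small} is at most $\cI/3$. Then fix $r_1$ so that the part of the third term over $\{r<r_1\}$ is at most $\cI/3$. The remaining part is $O(E)$. Since $\cI$ is finite, we conclude that $\cI\lesssim E$.\qed

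\section{Propagation of singularities}\label{sec:waves}

Write $\Box=\partial_t^2+\Delta$, and let $(\tau,\zeta)$ be the variables dual to $(t,x)$. On $\R\times M$ a wave is microlocally smooth away from $\{|\tau|=|\zeta|\}$. So for waves, local regularity in $H^s(\R;L^2)$ and in $H^s$ are equivalent there. This gives (ii)$\Rightarrow$(i) and (ii)$\Rightarrow$(iii) in Theorem \ref{thm:waves}. For the converse we prove the following.

\begin{proposition}\label{prop:gain}
There is $c>0$, depending only on $X$ and $g$, with the following property. If a wave $u$ is $H^{s-c}$ at $(0,p)$, and is $H^s$ along every geodesic arriving at $p$ at time $0$, then it is $H^s$ at $(0,p)$.
\end{proposition}
\begin{proof}
\emph{Step 1: an escape function.} For small $\eps>0$ consider the compact set
$$\Lambda_\eps=\{|t|+r\leq6\eps,\ \sigma\leq-\eps/2\}\subset\R\times SM.$$
We claim that $u$ is microlocally $H^s$ on $\Lambda_\eps$ if $\eps$ is small. Otherwise take singular points in $\Lambda_{\eps_n}$ with $\eps_n\to0$, and follow their geodesics backwards for time $T_0/2$. By \eqref{eq:sigma}, $\sigma\leq-\eps_n/2$ along them, so they avoid $p$. By Lemma \ref{lem:geod}, a subsequence converges to a geodesic arriving at $p$ at time $0$. By H\"ormander's theorem, and since the $H^s$ wave front set is closed, $u$ is not $H^s$ along it. This is a contradiction.

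Let $\chi_0(y)=e^{-1/y}$ for $y>0$ and $\chi_0(y)=0$ otherwise. Let $\chi_1\geq0$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-\frac12,\infty)$. Put
$$G(t,r,\sigma)=\chi_0\big(2\eps-4\sigma-r-(t^2+\eps^2)^{1/2}\big)\,\chi_1(\sigma/\eps).$$
This function is supported in $\{|t|+r\leq6\eps\}$. Let $\cH=\partial_t+H$. By \eqref{eq:sigma}, the argument of $\chi_0$ decreases along $\cH$ at a rate at least $1$. Hence
\begin{equation}\label{eq:escape}
\cH G\leq-c_0\Theta_0^2+CF_{\rm in}^2.
\end{equation}
Here $c_0>0$, $\Theta_0(t,x)$ is a cutoff equal to $1$ near $(0,p)$, and $F_{\rm in}\in C_c^\infty(\R\times SM)$ equals $1$ on $\Lambda_\eps$ and is supported close to it, where $u$ is microlocally $H^s$.

\emph{Step 2: dyadic pieces.} Choose a cutoff $\Theta$ equal to $1$ near $(0,p)$, with support so small that
$$\Theta u\in H^{s-c}(\R;L^2),\qquad\Box(\Theta u)\in H^{s-c-1}(\R;L^2).$$
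Fix $\eps$ in Step 1 so small that $\Theta=1$ on $\{|t|+r\leq9\eps\}$. From now on constants may depend on $\eps$ and $u$. Let $\psi\in C_c^\infty((-2,-\frac12))$ generate a dyadic partition of unity, and for $h=2^{-n}$ put
$$w=w_h=\psi(hD_t)(\Theta u),\qquad n_h=\|w\|+h\|\Box w\|.$$
Positive frequencies are treated by passing to $\bar u$. We have $\sum_hh^{-2(s-c)}n_h^2<\infty$, and $\Box w=O(h^\infty)$ in $L^2(\{|t|+r\leq8\eps\})$. By the spectral theorem, the Fourier transform of $w$ in $t$ takes values in $\cD_2$. Apply Theorem \ref{thm:morawetz} to it, with $k=|\tau|$ and $a=\frac12$. For $\delta\geq h$ we get
\begin{equation}\label{eq:nonconc}
\int_{r<4\delta}|w|^2\lesssim\delta^{1/2}n_h^2.
\end{equation}

\emph{Step 3: the calculus away from $p$.} Let $\delta$ be a small positive power of $h$, fixed below. Call a smooth function $F$ on $\R\times SM$ \emph{admissible} if it is supported in $\{|t|+r\leq7\eps,\ r\geq\delta/2\}$ and its $j$-th derivatives are $O(\delta^{-C_j})$. Choose $\tilde\psi\in C_c^\infty((-2,-\frac12))$, nonnegative and equal to $1$ near the support of $\psi$, and put
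$$\widetilde F=|\tau|\,\tilde\psi(\tau)\,\tilde\psi(-|\zeta|)\,F(t,x,\zeta^\sharp/|\zeta|),\qquad\mu(F)=\operatorname{Re}\big(\Op_h(\widetilde F)w,w\big).$$
Since $M$ has polynomially bounded geometry, we can define the semiclassical quantization using $O(\delta^{-C})$ charts, in which the metric, $\xi$ and a partition of unity have $j$-th derivatives $O(\delta^{-C_j})$. The remainders in the composition formula and in the sharp G\aa rding inequality are controlled by finitely many seminorms of the symbols \cite[Chapters 4, 9, 14]{Zw}. So there is $C_0\geq1$ such that the following hold for the functions used below, with $\cR=O(h\delta^{-C_0}n_h^2)+O(h^\infty)$. The exponent $C_0$ depends only on $X$ and $g$.
\begin{enumerate}
\item[(1)] If $F\geq0$, then $\mu(F)\geq\cR$.
\item[(2)] If $F=F(t,x)\geq0$, then $\frac12\int F|w|^2+\cR\leq\mu(F)\leq2\int F|w|^2+\cR$. If $F=g(V(t,x),v)$, then $\mu(F)=h\operatorname{Im}\int(Vw)\bar w+\cR$.
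\item[(3)] $\mu(\cH F)=\cR$.
\end{enumerate}
Here (1) is the sharp G\aa rding inequality. For (2) we also use that $w=\tilde\psi(hD_t)w$, and that a symbol vanishing on $\{|\zeta|=|\tau|\}$ is a multiple of the symbol $|\zeta|^2-\tau^2$ of $h^2\Box$, so contributes $\cR$. For (3), commute $h^2\Box$ with $\Op_h(\widetilde F/|\tau|)$. The Poisson bracket of their symbols equals $2\widetilde{\cH F}$ on the characteristic set.

\emph{Step 4: the commutator across $p$.} Put
$$G_\delta=G\big(t,\beta(r/\delta)r,\beta(r/\delta)\sigma\big),\qquad\chi_\delta=1-\beta(2r/\delta).$$
Then $G_\delta=G$ for $r\geq2\delta$. On the support of $\chi_\delta$, $G_\delta$ equals $G^0(t)=G(t,0,0)$. By \eqref{eq:sigma}, $\cH G_\delta$ is bounded uniformly in $\delta$. So \eqref{eq:escape} gives
\begin{equation}\label{eq:escape2}
\cH G_\delta\leq-c_0\Theta_0^2+CF_{\rm in}^2+C\chi_{4\delta}.
\end{equation}
Apply (3) to the admissible function $(1-\chi_\delta)G_\delta$, and then (2). We obtain
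$$\mu\big((1-\chi_\delta)\cH G_\delta\big)=h\operatorname{Im}\int G^0(\nabla\chi_\delta\cdot\nabla w)\bar w+\cR.$$
Pairing $\Box w$ with $\chi_\delta G^0w$ and taking imaginary parts shows that the right side equals
$$h\operatorname{Im}\int\chi_\delta\,\partial_tG^0\,(\partial_tw)\bar w+\cR=O\Big(\int_{r<\delta}|w|^2\Big)+\cR.$$
Now multiply \eqref{eq:escape2} by $1-\chi_\delta$, and use (1), (2) and \eqref{eq:nonconc}. The result is
$$\|\Theta_0w\|^2\lesssim\|\Op_h(\widetilde F_{\rm in})w\|^2+(\delta^{1/2}+h\delta^{-C_0})\,n_h^2+O(h^\infty).$$
In the first term on the right we may use a quantization independent of $\delta$.

Choose $\delta$ and $c$ by $\delta^{1/2}=h\delta^{-C_0}=h^{2c}$. Multiply by $h^{-2s}$ and sum over $h$. The first term is summable because $u$ is microlocally $H^s$ on the support of $F_{\rm in}$, and the second by Step 2. The commutators $[\psi(hD_t),\Theta_0]$ gain one derivative in $t$, and $c<1$. Hence $\Theta_0u\in H^s(\R;L^2)$.
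\end{proof}

\subsection*{Proof of Theorem \ref{thm:waves}}
By the spectral theorem, every wave is $H^{s_0}$ at $(t_0,p)$ for some $s_0$. Finitely many applications of Proposition \ref{prop:gain} give (i)$\Rightarrow$(ii), and time reversal gives (iii)$\Rightarrow$(ii). The converse implications were noted above.\qed

\subsection*{Proof of Theorem \ref{thm:poisson}}
By \eqref{eq:hardy} with $b=1$, we have $\int_{r<s}|u|^2\lesssim s\|u\|_{\cD_1}^2$ near each singular point. The rest of $M$ is covered, with bounded overlap, by $O(s^{-C})$ almost flat discs of radius at most $s$. Suppose $u$ lies in the spectral subspace of $[0,\Lambda]$ and has mean zero on all these discs. Poincar\'e's inequality gives $\|u\|^2\lesssim s(1+\Lambda)\|u\|^2$, so $u=0$ if $s(1+\Lambda)$ is a small constant. Hence the spectrum is discrete and its counting function is polynomially bounded. So $U(t)=e^{-it\sqrt\Delta}$ has a distributional trace.

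By complex conjugation we may assume $T>0$. If there is no $T$-periodic broken geodesic, then no broken geodesic of length $T$ starts and ends at the same point of $\Sigma$, or with the same velocity in $SM$. By the compactness in Lemma \ref{lem:geod}, the same is true with small neighborhoods in place of the point or velocity, and for all lengths near $T$. We can therefore write the identity as a finite sum $\sum_iB_iA_i$ plus an operator with kernel in $C_c^\infty(M\times M)$, where each pair is of one of two kinds:
\begin{itemize}
\item $A_i=B_i$ is a cutoff equal to $1$ near a point of $\Sigma$ and supported in such a neighborhood;
\item $A_i$ and $B_i$ are compactly supported pseudodifferential operators of order zero on $M$, microsupported in such a neighborhood of a velocity.
\end{itemize}
All these operators act on every $\cD_s$.

Let $f\in\cD_{-n}$ and $u=U(t)B_if$. Up to a smooth term, $u$ is the negative frequency part of $2\cos(t\sqrt\Delta)B_if$, which has finite propagation speed. So the singularities of $u$ at time $0$ lie in the support, respectively the microsupport, of $B_i$. By Theorem \ref{thm:waves}, every later singularity is joined to one of these by a broken geodesic. Hence $A_iu(t)$ is smooth for $t$ in a fixed neighborhood of $T$. By the wave equation it is smooth with values in every $\cD_n$.

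By the closed graph theorem, $A_iU(t)B_i$ and all its $t$-derivatives are bounded from $\cD_{-n}$ to $\cD_n$ near $T$, for every $n$. So its trace is smooth there. By cyclicity of the trace, the same holds for $U(t)$.\qed

\section{Examples}\label{sec:examples}

\begin{enumerate}
\item Theorems \ref{thm:exp}--\ref{thm:morawetz} apply to every subanalytic cusp in the sense of \cite{GG}, in any dimension and with no Morse condition on the function $S$ of that paper. For surfaces, \cite{GG} parametrizes the geodesics by a circle in their cyclic order, and the resulting map can be discontinuous. This does not contradict Theorem \ref{thm:exp}. It means that the cyclic parametrization of $\cG_p$ is then not continuous, although $\cG_p$ still has the \v Cech cohomology of a circle.

\item The complex surface singularities $x^2+y^2+z^n=0$, $n\geq3$, have both thick and thin parts and are not even bi-Lipschitz equivalent to cones; see \cite{BNP}. Our theorems apply to projective surfaces with such points, and indeed to all normal projective surfaces.

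\item Let $X$ be the round sphere $S^2$, and let $\Sigma$ be a point on the equator. The mass of the highest weight spherical harmonics converges to arc length on the equator, against which $\dist(x,\Sigma)^{-1}$ is not integrable. So Theorem \ref{thm:morawetz} fails for $a=1$.

\item Subanalyticity cannot be replaced by closeness of the metric to a model. Rotate the graph of $f(z)=z^2+z^3\sin(z^{-3/2})$ about the $z$-axis. The ratio of the induced metric to that of the standard cusp tends to $1$ at the tip. But $f'$ has zeros accumulating at $0$, and the corresponding parallels are closed geodesics. So geodesics are trapped arbitrarily close to the tip, and no field satisfying \eqref{eq:sigma} exists.
\end{enumerate}

\end{document}
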